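\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=0.8in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bT}{\mathbf T}
\newcommand{\be}{\mathbf e}
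\newcommand{\sfd}{\mathsf d}
\newcommand{\sfm}{\mathsf m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\dV}{\,d\|V\|}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Rectifiability of the singular set of stationary varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the singular set of a stationary integral $m$-varifold in a smooth Riemannian manifold is countably $(m-1)$-rectifiable, for every $m\ge 2$ and in every codimension. The singular points at which the varifold decays to a plane at a polynomial rate form a countably $(m-2)$-rectifiable set. At no singular point does the varifold have contact of infinite order with a smooth $m$-dimensional submanifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cN$ be a smooth Riemannian manifold without boundary, of dimension $m+n$ with $m\ge2$ and $n\ge1$. An integral $m$-varifold $V$ in $\cN$ is described by a Radon measure $\|V\|=\Theta\,\cH^m\llcorner E$, where $E$ is $m$-rectifiable and $\Theta$ takes values in the positive integers, see \cite{Simon}. It is \emph{stationary} if $\int\Div_{TV}\xi\dV=0$ for all compactly supported vector fields $\xi$ on $\cN$. A point of $\spt V$ is \emph{regular} if near it $V$ is an integer multiple of a smooth embedded minimal submanifold. The other points of the support form $\Sing(V)$. We call a set \emph{countably $k$-rectifiable} if, up to an $\cH^k$-null set, it is contained in countably many $k$-dimensional $C^1$ submanifolds.

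Allard \cite{Allard} proved that the regular points are dense in the support. Brena, De Lellis and Franceschini \cite{BDF} proved that in Euclidean space the support is $C^\infty$ rectifiable, improving on results of Brakke \cite{Brakke} and Menne \cite{MenneC2}. Two recent preprints of OpenAI go much further: $\cH^m(\Sing(V))=0$ in Euclidean spaces and round spheres \cite{OAI1}, and $\dim_{\cH}\Sing(V)\le m-1$ in Euclidean spaces \cite{OAI2}. The dimension bound is sharp, but it does not give $\sigma$-finiteness of $\cH^{m-1}$ on the singular set, nor any structure. In a general Riemannian manifold even almost everywhere regularity was, to our knowledge, open. Our main result is the following.

\begin{thm}[Rectifiability]\label{t:main}
Let $V$ be a stationary integral $m$-varifold in $\cN$. Then $\Sing(V)$ is countably $(m-1)$-rectifiable. In particular it has $\sigma$-finite $\cH^{m-1}$ measure and Hausdorff dimension at most $m-1$, and $\cH^m$-almost every point of $\spt V$ is regular.
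\end{thm}

All our statements are local, so we regard $\cN$ as isometrically embedded in some $\R^{m+\bar n}$, where $V$ has bounded generalized mean curvature. Balls of $\R^{m+\bar n}$ are denoted by $\bB_r(z)$. We call a singular point $z$ \emph{fast} if for some $\delta>0$ and all small $r$
\begin{equation}\label{e:fast}
\min_\pi\ r^{-m-2}\int_{\bB_r(z)}\dist(X-z,\pi)^2\dV\le r^\delta\,,
\end{equation}
where $\pi$ ranges over the $m$-planes. Otherwise we call it \emph{slow}.

\begin{thm}[Fast singular points]\label{t:fast}
The fast singular points of $V$ form a countably $(m-2)$-rectifiable set, which is countable if $m=2$.
\end{thm}

\begin{thm}[Strong unique continuation]\label{t:suc}
Let $z\in\spt V$ and let $\Sigma\ni z$ be a smooth $m$-dimensional submanifold, not necessarily minimal, such that
\[
\int_{\bB_r(z)}\dist(X,\Sigma)^2\dV=o(r^N)\qquad\text{for every }N\in\mathbb N\,.
\]
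Then $z$ is a regular point.
\end{thm}

Both dimensions are optimal: consider two planes meeting along an $(m-1)$-plane, and the product of a branched holomorphic curve with $\R^{m-2}$. If $\Sigma$ is minimal, Theorem \ref{t:suc} and classical unique continuation give $\spt V\subset\Sigma$ near $z$, which is \cite[Conjecture 1.5]{BDD}. Together with \cite[Theorem 1.3]{BDF}, Theorem \ref{t:suc} also shows that the points in \cite[Conjecture 1.1]{BDF} are regular. This last consequence is already obtained by the argument of \cite{OAI1}.

We do \emph{not} prove that $\cH^{m-1}(\Sing(V))$ is locally finite. Nor do we decide whether the slow singular points with a planar tangent cone form an $\cH^{m-1}$-null set.

Let us recall the other results closest to ours. Naber and Valtorta \cite{NV} proved that the points with \emph{no} planar tangent cone form a countably $(m-1)$-rectifiable set. Dimension bounds for the whole singular set under further hypotheses are in \cite{HS,KMW}. For area-minimizing currents, rectifiability of the singular set is due to Krummel and Wickramasekera and to De Lellis, Minter and Skorobogatova, see \cite{KW,DSk,DMS}. Strong unique continuation for such currents is proved in \cite{BD}.

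\section{Strategy of the proof}

We use Almgren's frequency function \cite{Almgren,DS}. Its monotonicity rests on comparing the mass excess, which appears in the inner variation, with the tilt excess, which appears in the outer variation. For stationary varifolds the two need not agree up to higher order terms, as catenoidal necks show. The decisive discovery of \cite{OAI1} is that only \emph{one} inequality between them is needed, and that this inequality holds. We prove a version which allows mean curvature and has a better rate. No result of \cite{OAI1,OAI2} is assumed.

We then show that the total pinching of the frequency is finite at \emph{every} singular point. At slow points the frequency is taken with respect to planes, as in \cite{KW}. At fast points it is taken with respect to minimal surfaces, which are repeatedly corrected by a Jacobi field as in \cite{BDF} and \cite{OAI1}. Finally, pinching controls the flatness of the singular set, following the principle of \cite{NV,DMSV}.

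\subsection{The signed excess inequality}\label{s:signed}
Write $X=(x,y)\in\R^m\times\R^{\bar n}$, $p(X)=x$ and $\bC_r(x)=B_r(x)\times\R^{\bar n}$. Let $V$ be an integral $m$-varifold in such a cylinder, with generalized mean curvature bounded by $\Lambda$. We denote by $T$ the orthogonal projection onto its tangent plane, and by $\be=\sum_{i\le m}|T^\perp e_i|^2$ its tilt. Given an integer $Q\ge1$, set
\begin{equation}\label{e:measures}
\tau=p_\sharp(\be\|V\|)\,,\qquad \nu=p_\sharp\|V\|-Q\,dx\,,\qquad\sigma=\nu-\tfrac12\tau\,,\qquad\mu=\tau+|\nu|\,.
\end{equation}
A triple $(x,r,E)$ is \emph{admissible} if $V$ is defined in $\bC_{8r}(x)$, $\mu(B_{8r}(x))\le Er^m$ and $r\Lambda\le E\le\eps_0$. Here $\eps_0=\eps_0(m,\bar n,Q)$ is small.

\begin{thm}[Signed excess]\label{t:signed}
There are $\beta>0$ and $C$, depending only on $m,\bar n,Q$, with the following property. If $(0,1,E)$ is admissible and $\zeta\ge0$ is Lipschitz and vanishes outside $B_1$, then
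\[
\int\zeta\,d\sigma\le C\Lip(\zeta)\,E\,\varpi(E)\,,\qquad\text{where }\ \varpi(E)=\exp(-|\log E|^\beta)\,.
\]
\end{thm}

For stationary varifolds in Euclidean space this is \cite[Theorem 3.1]{OAI1}, with $|\log E|^{o(1)}$ in place of $|\log E|^\beta$. Our proof has the same general outline as theirs. One selects points around which $\sigma$ is almost nonnegative at all scales, compares the mass excess with a truncated distance from the sheets, and concludes by a packing argument. We replace their heat potentials by an elementary cancellation lemma, and we argue by induction on the number of groups of sheets.

\subsection{Flatness of the singular set}
Theorems \ref{t:main} and \ref{t:fast} will be deduced from the next statement.

\begin{prop}\label{p:flat}
Let $k=m-1$ for the slow singular points and $k=m-2$ for the fast ones. Each of the two classes is a countable union of sets $S$ with the following property. There are $C_S,r_S>0$ and, for $z\in S$ and dyadic $r\le r_S$, numbers $\fp(z,r)\ge0$ and $k$-dimensional subspaces $L(z,r)$, such that $\sum_r\fp(z,r)\le C_S$ and
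\begin{equation}\label{e:flat}
\dist\big(z'-z,L(z,r)\big)^2\le C_S\,r^2\big(\fp(z,r)+\fp(z',r)\big)\qquad\text{if }z'\in S,\ |z'-z|\le r\,.
\end{equation}
\end{prop}

\section{Preliminaries}

The lemmas of this section are proved in the Appendix. Constants $C,c>0$ may change from line to line, and the exponent $\beta$ in $\varpi$ may be decreased finitely many times. A dot denotes $r\frac{d}{dr}$.

\subsection{Sheets over a plane}
For the space $(\mathcal A_Q,\cG)$ of unordered $Q$-tuples we refer to \cite{DS}. We use the following Lipschitz approximation, see \cite[Chapter 3]{Almgren}, \cite[5.4]{Brakke} and \cite{MenneSP}.

\begin{thm}\label{t:lip}
In the setting of Section \ref{s:signed}, assume that $r\Lambda\le\eps_0$, $\tau(B_{4r})\le\eps_0r^m$, $\|V\|(\bC_{4r})\le(Q+1)\omega_m(4r)^m$ and $|\nu(B_r)|\le\frac12\omega_mr^m$. Then there are a $C$-Lipschitz map $f:B_r\to\mathcal A_Q(\R^{\bar n})$ and a Borel set $K\subset B_r$ such that $V$ coincides over $K$ with the graph of $f$, with multiplicities, and
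\[
|B_r\setminus K|+\|V\|\big(p^{-1}(B_r\setminus K)\big)\le C\tau(B_{4r})\,.
\]
\end{thm}

By the area formula, under these assumptions
\begin{equation}\label{e:mutau}
\mu(B_r)+\int_{B_r}|Df|^2\le C\tau(B_{4r})\,.
\end{equation}

\begin{lem}\label{l:sheets}
Let $(x,r,E)$ be admissible, $b=r\sqrt E$ and $s_0=2+2/m$. There is $P=P(x,r)\in\mathcal A_Q(\R^{\bar n})$, independent of $E$, such that:
\begin{itemize}
\item[(a)] $\dist(y,P)\le CrE^{1/(m+2)}$ on $\spt V\cap\bC_{3r/2}(x)$, and $\int_{\bC_{3r/2}(x)}\dist(y,P)^{s_0}\dV\le Cb^{s_0}r^m$;
\item[(b)] $\|V\|(\bC_{r/2}(x)\cap\{|y-y_0|\le Cb\})\ge cr^m$ for every point $y_0$ of $P$;
\item[(c)] $\cG(P(x',r'),P)\le Cb$ if $r'\ge r/2$ and $B_{2r'}(x')\subset B_{2r}(x)$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(d)] on any Borel set where $\mu\le t\,dx$, with $t\le\eps_0$, we have $|\sigma|\le Ct\,\tau$.
\end{itemize}
\end{lem}

\subsection{A cancellation lemma}

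\begin{lem}\label{l:cancel}
Let $\bar\mu$ be a finite measure on $\R^m$, $g$ a bounded Borel function and $j_0\le j_1$ integers. There are a Borel set $F\subset\{g>0\}$, functions $U_j\ge0$ for $j_0\le j\le j_1$, and a measure $0\le\mathbf n\le g_-\bar\mu$, such that the following holds for all Lipschitz $\zeta\ge0$, with $C=C(m)$.
\begin{itemize}
\item[(a)] If $x\in F$, then $\sum_jU_j(x)\le Cg(x)$. If in addition $\zeta$ vanishes outside $B_{2^{-j}}(x)$, then
\[
\int\zeta g\,d\bar\mu\ge-C2^{-j}\Lip(\zeta)\,U_j(x)\,\bar\mu(B_{m2^{-j}}(x))\,.
\]
\item[(b)] $\displaystyle\int\zeta g\,d\bar\mu\le\int_F\zeta g\,d\bar\mu+\int\Big(C2^{-j_0}\sup_{B_{C2^{-j_0}}(x)}|\nabla\zeta|-\zeta(x)\Big)\,d\mathbf n(x)$.
\end{itemize}
\end{lem}

\subsection{Minimal surfaces as models}\label{s:models}
Let $V$ be stationary in $\cN$, and let its tangent cone at $z$ be a unique plane with multiplicity $Q$. A \emph{model of radius $r$} is a minimal $m$-dimensional submanifold $M\subset\cN$ with the following properties. It is a geodesic ball of radius $r$ about the point $o\in M$ nearest to $z$, we have $|z-o|<r/4$, and
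\[
\kappa=r+\sum_{i=0}^{10}r^{i+1}\sup|\nabla^i\mathrm{II}_M|
\]
is small. Here $\mathrm{II}_M$ is the second fundamental form in $\R^{m+\bar n}$. In the rest of this section the model is rescaled to radius $1$.

Let $p$ be the nearest point projection onto $M$, let $B_s\subset M$ be the geodesic ball about $o$, and let $\bT_s=\{X:p(X)\in B_s,\ |X-p(X)|<\frac12\}$. Fix an orthonormal frame of the normal bundle of $M$ in $\cN$ by radial parallel transport. On $\cN\cap\bT_1$ we use the coordinates $x=p(X)\in M$ and $y\in\R^n$, where $y$ lists the components of $X-p(X)$ in this frame. The projection $T$, the tilt $\be$, scalar products and the weight $\|V\|_0$ refer to the \emph{product} metric of $M\times\R^n$. The measures $\tau,\nu,\sigma$ are defined as in \eqref{e:measures}, using $\|V\|_0$ and the volume of $M$.

We say that $M$ has \emph{size} $\eps$ if $|y|\le\eps$ on $\spt V\cap\bT_1$ and $\int_{\bT_1}\be\dV\le\eps^2$. Its \emph{average} is
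\[
\av(M)=\sup\Big\{\int\zeta(x)\cdot y\dV:\ \zeta\in C^1_c(B_1;\R^n),\ \|\zeta\|_{C^1}\le1\Big\}\,.
\]
It is \emph{$\eps$-centered} if it has size $\eps$ and $\av(M)\le\eps^{3/2}$.

\begin{lem}\label{l:interior}
If $M$ has small size, $\frac14\le s\le1$ and $0<\eta\le\frac1{10}$, then
\[
\sup_{\spt V\cap\bT_{s-\eta}}|y|^2+\int_{\bT_{s-\eta}}\be\dV\le\eta^{-C}\int_{\bT_s}|y|^2\dV\,.
\]
\end{lem}

In the next three lemmas $M$ has size $\eps$ and $|\log\eps|^{-k_*}\le\eta\le\frac1{10}$. The number $k_*$ is arbitrary, and $\eps$ is small depending on $k_*$. Thus $\eta^{-C}$ is absorbed by any positive power of $\eps$ or of $\varpi(\eps)$.

\begin{lem}\label{l:curved}
If $\zeta\in C^1_c(B_{1-\eta})$, then $|\int\zeta\,d\nu|\le C\|\zeta\|_{C^1}\eps^2$. If moreover $\zeta\ge0$, then $\int\zeta\,d\sigma\le C\|\zeta\|_{C^1}\eps^2\varpi(\eps)$.
\end{lem}

Let $\rho$ be the distance from $o$ in $M$ and $Z=\rho\nabla\rho+y$. Let $\phi(s)=(1-s^2)_+^4$ and $\psi(s)=-\phi'(s)/s$. Evaluating $\phi$ and $\psi$ at $|Z|/r$, we define
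\begin{equation}\label{e:quantities}
\begin{gathered}
a^2=r^{-m-2}\!\int\psi|y|^2\dV\,,\qquad w=2r^{-m}\Big(\int\phi\dV-Q\int_M\phi\Big)\,,\qquad D=r^{-m}\!\int\phi\,\be\dV\,,\\
G=-r^{-m-2}\!\int\psi\,y\cdot T^\perp Z\dV\,,\qquad\cR=r^{-m-2}\!\int\psi|T^\perp Z|^2\dV\,.
\end{gathered}
\end{equation}
These quantities are scale invariant. When $a>0$ we set
\begin{equation}\label{e:pinching}
J=\frac G{a^2}\,,\qquad\Pi=\frac{\cR}{a^2}-J^2=\frac1{a^2r^{m+2}}\int\psi\,|T^\perp Z+Jy|^2\dV\,.
\end{equation}
The number $1+J$ plays the role of the frequency, and $\Pi\ge0$ is its pinching.

\begin{lem}\label{l:ode}
Set $\mathsf E=\eps^2\varpi(\eps)$. For $\frac14\le r\le1-\eta$,
\begin{gather*}
|(a^2)^\cdot-2G|\le C(\kappa a^2+\mathsf E)\,,\qquad w\le G+C(\kappa a^2+\mathsf E)\,,\qquad|w|\le C\eps^2\,,\\
\dot w\ge2\cR-C\kappa\big(a^2+|w|+a\sqrt\cR\big)-C\mathsf E\,.
\end{gather*}
If $r\ge\frac34$, then also $w\ge-C(a^2+\mathsf E)$.
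\end{lem}

\begin{lem}\label{l:center}
\begin{itemize}
\item[(a)] There is a model $M'$ of radius $1-\eta$ with $\av(M')\le\eta^{-C}\eps^2$, which is a graph over $M$ with $C^{20}$ norm at most $\eta^{-C}(\av(M)+\eps^2)$. Suppose that $M$ is $\eps$-centered. Then $M'$ is $\eps'$-centered whenever it has size $\eps'\ge\eps^{5/4}$, and $\kappa(M')\le(1-\eta)\kappa(M)+\eps^{4/3}$. Moreover the values of $a^2$ and $w$ for the two models differ by at most $\eps^{9/4}$ at each radius in $[\frac12,1-\eta]$.
\item[(b)] Let $M$ be $\eps$-centered. Let $\Sigma$ be a fixed smooth $m$-dimensional submanifold through $z$, rescaled together with $M$. If $\spt V\cap\bT_1$ lies within distance $\eps^2$ of $\Sigma$, then $a(1-\eta)^2\le\eps^{9/4}$.
\item[(c)] Let $M,M'$ be models of comparable radii, possibly at different points, with sizes at most $C\eps$ and averages at most $C\eps^{3/2}$. On their common region, at a fixed distance from both boundaries, $M'$ is a graph over $M$ with $C^3$ norm at most $\eps^{5/4}$.
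\end{itemize}
\end{lem}

\section{Proof of the signed excess inequality}

For $P\in\mathcal A_Q$, let $\sep_qP$ be the largest $h$ such that $P$ contains $q$ points at mutual distances at least $h$. We set $\sep_1=\infty$ and $\sep_{Q+1}=0$. For a Borel set $\cZ\subset\R^{\bar n}$, let $\tau_\cZ=p_\sharp(\mathbf 1_\cZ(y)\,\be\|V\|)$.

Let $\cT(x,r)$ consist of the Lipschitz functions $0\le\varphi\le1$ which vanish outside $B_r(x)$ and satisfy
\[
|\nabla\varphi|\le C_0r^{-1}\varphi\,(1+|\log\varphi|)^2\,.
\]
It contains $\chi(|\cdot-x|/r)$, where $\chi(s)=\exp(-s^2/(1-s^2))$ for $|s|<1$ and $\chi(s)=0$ otherwise. We build partitions of unity on cubes by normalizing products of translates and dilates of $\chi$. For a suitable $C_0=C_0(m)$, the function attached to a cube $L$ belongs to $\cT(x,2\operatorname{diam}L)$ for all $x\in L$.

\begin{prop}\label{p:groups}
For each $q\in\{1,\dots,Q\}$ there are $\beta_q\in(0,1)$ and $\Gamma_q,l_q\ge1$ with the following property. Let $(x_0,r_0,E)$ be admissible with $l=-\log E\ge l_q$. Set $h=\Gamma_ql^{4m}r_0\sqrt E$ and $P_0=P(x_0,r_0)$, and assume $\sep_qP_0\ge h$. Then, for all $\varphi\in\cT(x_0,r_0)$ and all Borel sets $\cZ\subset\{\dist(\cdot,P_0)\ge h\}$,
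\[
\int\varphi\,d(\sigma+l^{-2}\tau_\cZ)\le\exp(-l^{\beta_q})\,Er_0^m\,.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:signed}]
We may assume that $l=-\log E$ is large. Take a partition of unity $\varphi_i$ on cubes of side $s=\exp(-l^{\beta_1}/4m)$, with centers $x_i$. Replacing $\zeta$ by $\sum\zeta(x_i)\varphi_i$ costs at most $C\Lip(\zeta)sE$. Proposition \ref{p:groups}, with $q=1$ and $\cZ=\emptyset$, gives $\int\varphi_i\,d\sigma\le C\exp(-l^{\beta_1}/2)E$. There are at most $Cs^{-m}$ terms, so the theorem holds with $\beta=\beta_1/2$.
\end{proof}

The rest of this section proves Proposition \ref{p:groups} by descending induction on $q$, with the convention $\beta_{Q+1}=\Gamma_{Q+1}=1$. Set $\theta=1/(128m)$ and $\beta_q=\theta\beta_{q+1}/2$. We choose $l_q$ large, depending on $m,\bar n,Q$ and on the constants for $q+1$, and then we set
\[
l_*=(2l_q)^{1/\theta}\,,\qquad\Gamma_q=100\,\Gamma_{q+1}\exp(l_*)\,.
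\]
No constant below depends on $l_q$ or $\Gamma_q$, and $o(1)$ refers to $l\to\infty$.

Assume $x_0=0$ and $r_0=1$. If $\sep_{q+1}P_0\ge h/100$, we apply the case $q+1$. Otherwise there are points $y_1,\dots,y_q$ of $P_0$, at mutual distances at least $h$, such that every point of $P_0$ lies within $h/100$ of one of them. We enlarge $\cZ$ to $\{\dist(\cdot,P_0)\ge h/20\}$ and write $\sigma^*=\sigma+l^{-2}\tau_\cZ$. There are two cases.
\begin{itemize}
\item[(I)] $l\le l_*$. Then $h\ge100$, and $\tau_\cZ$ vanishes on $B_{3/2}$ by Lemma \ref{l:sheets}(a).
\item[(II)] $l>l_*$. By a second induction, on $l$, we may assume the proposition for this $q$ and all triples $(x,r,E')$ with $l_q\le-\log E'\le l/2$.
\end{itemize}

\step1 \emph{Selection of the centers.} Set $t=\exp(-l^\theta)$ and
\[
\sfd(x,r)=\max\Big\{E,\ \sup_{s\ge r}s^{-m}\mu(B_s(x)\cap B_8)\Big\}\,,\qquad\sfm(x,r)=r^2\sfd(x,r)\,.
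\]
Both functions are continuous in $r$ and change by a bounded factor when $r$ is halved. The open set $\Omega=\{x:\sfd(x,0+)>t\}$ has measure at most $CE/t$. Consider its Whitney cubes $L$ which meet $B_{5/4}$, with sides $\ell(L)$ and partition of unity $\varphi_L$. Put $\rho(x)=2\operatorname{diam}L$ for $x\in L$, and $\rho(x)=0$ for $x\notin\Omega$. Then $\sfd(x,r)\le Ct$ for $r\ge\rho(x)$.

Let $\bar\mu$ be $t\,dx$ on these cubes and $\mu$ on $B_{5/4}\setminus\Omega$. Define
\[
g=\frac1{t|L|}\int\varphi_L\,d\sigma^*\quad\text{on }L\,,\qquad g=\frac{d\sigma^*}{d\mu}\quad\text{off }\Omega\,.
\]
Then $|g|\le C$ and $\bar\mu(\R^m)\le CE$. For Lipschitz $\zeta$ supported in $B_{9/8}$,
\begin{equation}\label{e:smoothing}
\Big|\int\zeta\,d\sigma^*-\int\zeta g\,d\bar\mu\Big|\le C\Lip(\zeta)\sum t\,\ell(L)|L|\,,
\end{equation}
where the sum runs over the cubes such that $\spt\varphi_L$ meets $\spt\zeta$.

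Apply Lemma \ref{l:cancel} with $2^{-j_0}$ comparable to $l^{-3}$. Take $j_1$ so large that $2^{-j_1}\le E$ and that the cubes with $\ell(L)\le2^{-j_1}$ have total measure at most $E^2$. Remove these cubes from $F$, and intersect $F$ with $B_1$. The function $(1+|\log\varphi|)^{-1}$ is $C_0$-Lipschitz. Hence on $B_{C2^{-j_0}}(x)$ we have $|\nabla\varphi|\le Cl^2(\varphi(x)+E)$. Lemma \ref{l:cancel}(b) and \eqref{e:smoothing} now give
\begin{equation}\label{e:reduction}
\int\varphi\,d\sigma^*\le\int_Fg\,d\bar\mu+CE^{1+1/(2m)}\,.
\end{equation}

Fix $x\in F$ and drop it from the notation. Suppose that $E\le\sfd(r)\le t/C$ and $r\le2^{-j_0}$; if $x\notin\Omega$, suppose also $r\ge E$. A ball centered in $B_{Cr}(x)$ whose $\mu$-density exceeds $t$ has radius at most $r$. So Vitali's lemma gives $t|\Omega\cap B_{Cr}(x)|\le C\sfd r^m$, and the cubes near $B_r(x)$ have side at most $Cr(\sfd/t)^{1/m}$. In particular $r\ge\rho(x)$ and $r\ge2^{-j_1}$. Write $\chi_r=\chi(|\cdot-x|/r)$, and $U(r)=U_j(x)$ for $2^{-j-1}<r\le2^{-j}$. Lemma \ref{l:cancel}(a) and \eqref{e:smoothing} yield
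\begin{equation}\label{e:lower}
r^{2-m}\int\chi_r\,d\sigma^*\ge-C\big(U(r)+(\sfd/t)^{1/m}\big)\sfm\,,\qquad\sum_jU_j(x)\le Cg(x)\le C\,.
\end{equation}

\step2 \emph{A Gronwall argument.} Let $\xi$ be the horizontal position vector based at $x$. Let $\tilde\chi_r$ be the function $-\chi'(s)/s$ evaluated at $s=|\xi|/r$. In this section we set
\[
A=2r^{2-m}\!\int\chi_r\,d\nu\,,\quad D=r^{2-m}\!\int\chi_r\,d\tau\,,\quad D_\cZ=r^{2-m}\!\int\chi_r\,d\tau_\cZ\,,\quad\cR=r^{-m}\!\int\tilde\chi_r|T^\perp\xi|^2\dV\,.
\]
All four are $O(\sfm)$. The first variation along $\chi_r\xi$ and \eqref{e:lower} give
\begin{equation}\label{e:inner}
\dot A=2(A-D)+2\cR+O(r\sfm)\,,\qquad A-D\ge-C\big(U+(\sfd/t)^{1/m}+l^{-2}\big)\sfm\,.
\end{equation}

Let $H>0$ be a function on $[r,r_1]$ with $|\dot H|\le H/2$, and let $Y=\sfm/H$. Assume $\sfd(r)\le t/C$. Assume also that $A-D\ge-\eps_k\sfm$ and $(A/H)^\cdot\ge-\eps_kY$ on the $k$-th dyadic interval below $r_1$. We claim that
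\begin{equation}\label{e:gronwall}
Y(r)\le C\,Y(r_1)\exp\Big(C\sum\nolimits_k\eps_k\Big)\,.
\end{equation}
Indeed, \eqref{e:mutau} gives $s^{2-m}\mu(B_s(x))\le CD(8s)$, so that
\[
Y(r)\le CY(r_1)+C\sup_{8r\le s\le r_1}D(s)/H(s)\,.
\]
Writing $D=A-(A-D)$, we see that $Y_k=Y(2^{-k}r_1)$ satisfies $Y_{k+1}\le CY_0+C\sum_{i\le k}\eps_iY_i$. This implies \eqref{e:gronwall}.

We use \eqref{e:gronwall} twice, as follows. Given $Y_*\ge Y(r_1)$, we decrease $r$ until $Y_*H(r)/r^2=l^{-1/8}t$. As long as $Y\le KY_*$ for a constant $K$, we have $\sfd\le KY_*H/r^2$, and this bound at least doubles at each dyadic step. Therefore
\begin{equation}\label{e:sum}
l^{2\theta}\sum_{\text{dyadic steps}}(\sfd/t)^{1/(2m)}\le C_K\,l^{2\theta-1/(16m)}=o(1)\,.
\end{equation}
In both applications there are at most $l$ steps, and we shall find $\sum\eps_k\le C+o(1)$ with $C$ independent of $K$. By continuity, $Y\le CY_*$ then holds on the whole range.

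\step3 \emph{The sheets do not drift.} Take $H\equiv1$, $r_1=2^{-j_0}$ and $Y_*=l^{3m}E$. By \eqref{e:inner} and Step 2, $\sfm(r)\le Cl^{3m}E$ down to the radius $r_*$ given by $tr_*^2=l^{3m+1/8}E$. We have $r_*\ge\rho(x)$, and $\sfm(r)\le Ctr^2$ for $\rho(x)\le r\le r_*$. Summing Lemma \ref{l:sheets}(c) over the dyadic scales, we obtain
\begin{equation}\label{e:nodrift}
\sfm(r)\le Cl^{3m+1/8}E\,,\qquad\cG(P(x,r),P_0)=o(h)\qquad\text{for }\rho(x)\le r\le\tfrac12\,.
\end{equation}
If $x\notin\Omega$, it follows from Lemma \ref{l:sheets}(a) that no point of $\spt V$ above $x$ has height in $\cZ$. By Lemma \ref{l:sheets}(d),
\begin{equation}\label{e:goodset}
g\le Ct\qquad\bar\mu\text{-a.e.\ on }F\setminus\Omega\,.
\end{equation}

From now on $x$ lies in a Whitney cube $L$. By \eqref{e:nodrift}, for $\rho(x)\le r\le\frac12$ both $\sep_qP(x,r)$ and $\dist(\cZ,P(x,r))$ are at least $h/40$. On the other hand $\Gamma_q(2\sqrt l)^{4m}l^{(3m+1)/2}\sqrt E=o(h)$. So in case (II) the proposition applies, with our set $\cZ$, to each admissible triple $(x,r,E')$ with
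\[
r\ge\rho(x)\,,\qquad r^2E'\le l^{3m+1}E\,,\qquad l^\theta/2\le-\log E'\le2\sqrt l\,.
\]
The triple $(x,\rho(x),Ct)$ and the function $\varphi_L$ give $g(x)\le l^{-10}$, hence $U\le Cl^{-10}$. Next take the triple $(x,r,8^m\sfd)$ and the function $\chi_r$, with $\lambda=-\log(8^m\sfd)$. Subtracting \eqref{e:lower} we get
\[
(\lambda^{-2}-l^{-2})D_\cZ\le C\big(U+(\sfd/t)^{1/m}+\exp(-\lambda^{\beta_q})\big)\sfm\,.
\]
Since $\lambda\le l^\theta+\log(t/\sfd)$, we conclude that
\begin{equation}\label{e:DZ}
D_\cZ\le C\big(l^{-2}+l^{2\theta}(\sfd/t)^{1/(2m)}\big)\sfm\qquad\text{if }\ 8^{-m}\exp(-\sqrt l)\le\sfd\le t/C\,.
\end{equation}
In case (I) this holds trivially.

\step4 \emph{Low frequency persists.} Let $\mathbf c=(c_1,\dots,c_q)$ with $|c_i-y_i|\le h/50$, and set $\Psi_{\mathbf c}(y)=\varsigma(\dist(y,\mathbf c))^2$. Here $\varsigma$ is smooth, $\varsigma(s)=s$ for $s\le h/8$, $\varsigma$ is constant for $s\ge h/4$, $0\le\varsigma'\le1$ and $|\varsigma''|\le C/h$. Thus $|\nabla\Psi_{\mathbf c}|^2\le4\Psi_{\mathbf c}$ and $|D^2\Psi_{\mathbf c}|\le C$, while $D^2\Psi_{\mathbf c}=2\,\mathrm{Id}$ off $\cZ$. Define
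\[
H_{\mathbf c}=r^{-m}\!\int\tilde\chi_r\Psi_{\mathbf c}\dV\,,\qquad G_{\mathbf c}=\tfrac12r^{-m}\!\int\tilde\chi_r\,\nabla\Psi_{\mathbf c}\cdot T\xi\dV\,,\qquad H=\min_{\mathbf c}H_{\mathbf c}\,.
\]
Since $\nabla\Psi_{\mathbf c}\perp\xi$, we have $G_{\mathbf c}^2\le H_{\mathbf c}\cR$. The first variations along $\chi_r\nabla\Psi_{\mathbf c}$ and $\tilde\chi_r\Psi_{\mathbf c}\xi$ give
\begin{equation}\label{e:outer}
G_{\mathbf c}=D+O\big(D_\cZ+\Lambda r^2H_{\mathbf c}^{1/2}\big)\,,\qquad\dot H_{\mathbf c}=2G_{\mathbf c}+O\Big(rH_{\mathbf c}+\sfd\sup_{\spt V\cap\bC_r(x)}\Psi_{\mathbf c}\Big)\,.
\end{equation}
By \eqref{e:nodrift}, the points of $P(x,r)$ lie in the balls $B_{h/50}(y_i)$, and each ball contains at least one of them. Lemma \ref{l:sheets}(a),(b) then shows that $H+\sfm$ is comparable to $(\sep_{q+1}P(x,r))^2+\sfm$. It also shows that, for a minimizing $\mathbf c$, the supremum in \eqref{e:outer} is at most $C(H+r^2\sfd^{2/(m+2)})$. At almost every $r$ we have $\dot H=\dot H_{\mathbf c}$ for a minimizing $\mathbf c$, and we write $G=G_{\mathbf c}$.

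For integers $i\in[\sqrt l/2,\sqrt l]$, let $t_i=\exp(-i)$ and let $s_i=s_i(x)$ be the largest radius with $\mu(B_{s_i}(x))\ge t_is_i^m$. It exists because $x\in\Omega$. Suppose that for some $i$
\begin{equation}\label{e:low}
(\sep_{q+1}P(x,r_1))^2\ge l^{1/4}\,\sfm(r_1)\,,\qquad\text{where }r_1=8s_i\,.
\end{equation}
We apply Step 2 with this $H$ and $Y_*=Y(r_1)\le Cl^{-1/4}$. As long as $Y\le KY_*$, we have $|G|/H\le C\sqrt Y=o(1)$ and $|\dot H|\le H/2$. From \eqref{e:inner}, \eqref{e:outer} and $\cR\ge G^2/H$ we get
\[
\Big(\frac AH\Big)^\cdot\ge\frac{2(A-D)}H\Big(1-\frac GH\Big)+\frac{2G(G-D)}{H^2}-C\big(r+\sfd^{2/(m+2)}\big)Y\,.
\]
The factor $1-G/H$ lies in $[\frac12,\frac32]$, so only the \emph{lower} bound on $A-D$ is needed. The second term is at least $-CD_\cZ/H-CrY$, because $\Lambda\le\sfd$. By \eqref{e:inner}, \eqref{e:DZ} and \eqref{e:sum}, the errors sum to $C+o(1)$.

Hence $Y\le CY_*$ down to a radius $r_2\ge\rho(x)$ with $H(r_2)=l^{-1/8}tr_2^2/Y_*$. At that radius $\sep_{q+1}P(x,r_2)\ge cl^{1/16}r_2\sqrt t$. Between $r_2$ and $\rho(x)$ the configuration moves by at most $Cr_2\sqrt t$. Therefore
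\[
\sep_{q+1}P(x,\rho(x))\ge cl^{1/16}\rho(x)\sqrt t\,.
\]
Since $(l^\theta)^{4m}=l^{1/32}$, the case $q+1$ of the proposition applies to the triple $(x,\rho(x),Ct)$ and the set $\cZ$. So \eqref{e:low} implies
\begin{equation}\label{e:gsmall}
g(x)\le C\exp\big(-(l^\theta/2)^{\beta_{q+1}}\big)\,.
\end{equation}

\step5 \emph{High frequency is rare.} Let $F_1$ be the set of points of $F\cap\Omega$ where \eqref{e:gsmall} fails. At such a point \eqref{e:low} fails for every $i$. Fix $i$ and let $r=8s_i(x)$. By \eqref{e:mutau}, $D\ge c\,\sfm$, and $\sfm$ is comparable to $t_ir^2$. Choose the points $c_1,\dots,c_q$ in $P(x,r)$. Then $\Psi_{\mathbf c}^{1/2}\le\dist(y,P(x,r))+l^{1/8}\sqrt\sfm$, and \eqref{e:outer} and \eqref{e:DZ} give $G_{\mathbf c}\ge c\,\sfm$.

Let $2\gamma<2$ be the exponent conjugate to $s_0$. H\"older's inequality and Lemma \ref{l:sheets}(a) turn the last bound into a reverse H\"older inequality:
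\[
(l^{-1/4}t_i)^\gamma\,r^m\le C\int_{\bC_r(x)}\be^\gamma\dV\,.
\]
After increasing $C$, we may restrict the integral to $\{\be\ge cl^{-1/4}t_i\}$.

We finish as in Gehring's lemma \cite{Gehring}. The sets $O_i=\bigcup_{x\in F_1}B_{8s_i(x)}(x)$ decrease with $i$. By Vitali's lemma and the maximality of $s_i$,
\[
\mu(O_i)\le Cl^{1/4}\,(l^{-1/4}t_i)^{1-\gamma}\int_{p^{-1}(O_i)\cap\{\be\ge cl^{-1/4}t_i\}}\be^\gamma\dV\,.
\]
Summing the geometric series in $t_i$ under the integral sign gives $\sum_{i\ge k}\mu(O_i)\le Cl^{1/4}\mu(O_k)$. So these sums decrease by a factor $1-cl^{-1/4}$ at each step, and the last set has $\mu(O_i)\le Cl\exp(-cl^{1/4})E$.

Each $x\in F_1$ is the center of a ball contained in this last set and with $\mu$-density greater than $t$. Hence $\bar\mu(F_1)=t|F_1|\le C\mu(O_i)$. Inserting this, \eqref{e:goodset} and \eqref{e:gsmall} in \eqref{e:reduction} gives $\int\varphi\,d\sigma^*\le\exp(-l^{\beta_q})E$ for $l\ge l_q$. \qed

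\section{The frequency function}

From now on $V$ is stationary in $\cN$, and constants may depend on the point $z\in\spt V$ under consideration.

\subsection{Slow points}
Assume $z=0$. For an $m$-plane $\pi$, define $a_\pi,D_\pi,G_\pi$ by \eqref{e:quantities}, with $M=\pi$, $Z=X$, $y=\pi^\perp X$ and the Euclidean metric. Define $w$ and $\cR$ in the same way, with the density $\Theta(0)$ in place of $Q$. These two do not depend on $\pi$. The first variations along $\phi X$, $\phi y$ and $\psi|y|^2X$ give
\begin{equation}\label{e:planar}
\begin{gathered}
\dot w=2\cR+O(r)\,,\qquad D_\pi=a_\pi^2+G_\pi+O(r)\,,\\
(a_\pi^2)^\cdot=2G_\pi+O\Big(ra_\pi^2+r^{-m-4}\!\int_{\bB_r}|y|^2|T^\perp X|^2\dV\Big)\,.
\end{gathered}
\end{equation}
Put $u=w+Cr$, with $C$ so large that $\dot u\ge2\cR+r$. Then $u(0+)=0$ and $u\ge r$. We have $|G_\pi|\le a_\pi\sqrt\cR$, and the last error term in \eqref{e:planar} is at most $C\cR(2r)$. Integrating,
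\begin{equation}\label{e:slowvar}
|a_\pi(r')-a_\pi(r)|\le C\sqrt{u(2r)}\qquad\text{for }r/2\le r'\le r\,.
\end{equation}
We also recall the standard height and tilt bounds \cite{Allard,Simon}:
\begin{equation}\label{e:standard}
r^{-2}\sup_{\spt V\cap\bB_r}|y|^2+r^{-m}\int_{\bB_r}\be\dV\le C\big(a_\pi(2r)^2+r^2\big)\,.
\end{equation}

Suppose that $\eps^2=a_\pi(32r)^2+r$ is small, depending on the point. By Allard's compactness theorem, $\Theta(0)$ is then an integer $Q$. By \eqref{e:standard} and \eqref{e:mutau}, the triple $(0,r,C\eps^2)$ is admissible for the part of $V$ near $\pi$. Taylor expansion of $\phi$ in $|y|^2$ gives $w=2r^{-m}\int\phi(|x|/r)\,d\nu-a_\pi^2+O(\eps^4)$. Theorem \ref{t:signed} and \eqref{e:planar} therefore yield
\begin{equation}\label{e:signedplanar}
u\le G_\pi+Cr+C\eps^2\varpi(\eps)\,.
\end{equation}

Let $a=\min_\pi a_\pi$, which also satisfies \eqref{e:slowvar}. Define $J$ and $\Pi$ by \eqref{e:pinching}, using a minimizing plane $\pi_r$. At almost every $r$ the derivative of $a$ is that of $a_{\pi_r}$.

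\begin{prop}\label{p:slow}
If $z$ is slow, then $u(Kr)/a(r)^2\to0$ as $r\to0$ for every $K$, and $\int_0\Pi\,\frac{dr}r<\infty$.
\end{prop}

\begin{proof}
Set $\hat I(r)=u(2r)/a(r)^2$. We first show that $\liminf\hat I=0$. Otherwise $a(r)^2\le Cu(2r)\to0$. Put $\bar u=u(128r)$. Averaging \eqref{e:signedplanar} over $[r,2r]$ and using \eqref{e:slowvar}, we get
\[
u(r)\le C\sqrt{\bar u\,(\bar u-u(r))}+o(\bar u)+Cr\,.
\]
Hence $u(r)\le(1-c)\bar u+Cr$. So $u$ and $a$ decay polynomially, and $z$ is fast, a contradiction.

Fix a small $c_0>0$, and take a small $r_0$ with $\hat I(r_0)\le c_1\ll c_0$. By \eqref{e:slowvar}, $\hat I\le Cc_1$ on $[r_0/32,r_0]$. Suppose that $\hat I\le c_0$ on $[r,r_0]$, with $r\le r_0/32$. By \eqref{e:slowvar}, $a$ changes by a factor close to $1$ on each dyadic interval, and $a_{\pi_r}(32r)\le Ca(r)$. Since $r_0\le u(2r_0)$, we also get $\int_r^{r_0}sa^{-2}\frac{ds}s\le Cc_1$. Set $I=u/a^2$ and $\gamma=|\log u|^{-3}$.

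Where $I\le\gamma$, we have $\Pi\le\cR/a^2\le\gamma\,\dot u/u$.

Where $I>\gamma$, we have $a^2\le\sqrt u$, so that $\varpi(a)=o(\gamma)$. By \eqref{e:signedplanar}, $J\ge I-\epsilon$ with $\epsilon=C(\varpi(a)+r/a^2)$. This implies $J(J-I)\ge-\epsilon I$. By \eqref{e:planar} and \eqref{e:standard},
\[
\dot I\ge2\Pi+2J(J-I)-C(r+a^2)I\ge2\Pi-C\gamma I-Cr/a^2\,.
\]
Moreover $I\le J+\epsilon$ and $J^2\le\cR/a^2\le I\dot u/u$, so $I\le C\dot u/u+Cr/a^2$.

Since $\gamma$ is increasing in $r$, in both cases
\[
\big(\max\{I,\gamma\}\big)^\cdot\ge\Pi-C|\log u|^{-3}\,\dot u/u-Cr/a^2\,.
\]
Integrating,
\[
I(r)+\int_r^{r_0/32}\Pi\,\frac{ds}s\le Cc_1+C|\log u(r_0)|^{-2}\,.
\]
As $\hat I(r)\le2I(2r)$, the assumption $\hat I\le c_0$ persists for all $r\le r_0$. Finally $c_1$ and $r_0$ can be taken arbitrarily small, so $I\to0$. The proposition follows from \eqref{e:slowvar}.
\end{proof}

\subsection{Fast points}
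Let $z$ be a fast singular point. By \eqref{e:fast} and \eqref{e:standard}, the optimal planes converge at a polynomial rate to a plane $\pi_0$. This is the tangent cone, with some multiplicity $Q$. After decreasing $\delta$ we may assume that $\delta\le\frac14$ and that $\spt V\cap\bB_{2r}(z)$ lies within $r^{1+2\delta}$ of $z+\pi_0$ for small $r$.

\begin{prop}\label{p:fast}
There are $\eta>0$, radii $R_j=(1-3\eta)^jR$ and $r_j=(1-\eta)R_j$, and $\eps_j$-centered models $M_j$ of radius $R_j$, with the following properties. For $r\in(r_{j+1},r_j]$, compute $a,w,J,\Pi$ and $I=w/a^2$ with respect to $M_j$. Then:
\begin{itemize}
\item[(a)] $\eps_j+\kappa(M_j)\le2R_j^{\delta/2}$, and $a(r)$ is comparable to $\eps_j$;
\item[(b)] $M_{j+1}$ is a graph over $M_j$ with rescaled $C^{20}$ norm at most $\eps_j^{4/3}$;
\item[(c)] $I$ converges to some $I_0\in(0,\infty)$, and $\int_0\big(\Pi+(J-I)^2\big)\frac{dr}r<\infty$;
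\item[(d)] $a(sr)/a(r)\to s^{I_0}$ as $r\to0$, locally uniformly in $s>0$.
\end{itemize}
\end{prop}

\begin{proof}
\step1 \emph{A starting scale.} The implicit function theorem provides a smooth minimal submanifold of $\cN$ through $z$ and tangent to $\pi_0$. Apply Lemma \ref{l:center}(a) to it with $\eta=\frac1{10}$. For any small $\bar r$ we obtain a $\bar r^\delta$-centered model of radius $\bar r$ with $\kappa\le\bar r^\delta$.

Suppose we have an $\eps$-centered model of radius $R$, and put $k=|\log\eps|$. If its restriction to radius $(1-k^{-2})R$ has size $\eps/4$, Lemma \ref{l:center}(a) gives an $\eps/2$-centered model of radius $(1-2k^{-2})R$. We repeat this as long as possible. Since $\sum k^{-2}$ is small, the radii stay above $\bar r/2$, and $\kappa$ stays below $C\bar r^\delta$. If the process never stopped, the models would converge to a minimal submanifold containing $\spt V$ near $z$. By the constancy theorem $z$ would then be regular.

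So the process stops at some $\eps$-centered model $M_0$ of radius $R$, with $\eps\le\bar r^\delta$. By Lemmas \ref{l:interior} and \ref{l:ode}, there is $C_1$, independent of $\bar r$, such that
\[
a(r)\ge k^{-C_1}\eps\quad\text{and}\quad I(r)\le k^{C_1}\qquad\text{for }r=(1-\eta)R\,,\quad\text{where }\eta=k^{-C_1-2}\,.
\]
This fixes $\eta$. We set $\eps_0=\eps$, which here denotes the first term of the sequence $\eps_j$.

\step2 \emph{The iteration.} Write $a_j,I_j$ for the quantities computed with respect to $M_j$. We construct the models so that, for suitable $C_2$ and $c=c(m,\delta)>0$,
\begin{equation}\label{e:iteration}
a_j(r_j)\ge\eta^{C_2}\eps_j\,,\qquad I_j(r_j)\le2k^{C_1}\,,\qquad\eps_j,\kappa(M_j)\le R_j^{\delta/2}\,,\qquad\eps_j\le\eps^c\,.
\end{equation}
This holds for $j=0$. Assume it up to the index $j$. By the last bound, $\eta$ satisfies the convention of Section \ref{s:models} with respect to $\eps_j$, with a fixed $k_*$. Put $\vartheta(r)=|\log r|^{-2}$. If $\bar r$ is small, then on $[r_{j+1},r_j]$
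\[
\kappa(M_j)\le\vartheta\,,\qquad\eps_j^2\varpi(\eps_j)+\eps_j^{9/4}\le\eta\,\vartheta\,a_j(r_j)^2\,.
\]

On this interval $a_j\le2a_j(r_j)$, because $r^{m+2}a_j^2$ is nondecreasing. Lemma \ref{l:ode} gives $w\ge-Ca_j(r_j)^2$ and $\dot w\ge\cR-C\vartheta(a_j(r_j)^2+|w|)$. Hence $\int_{r_{j+1}}^{r_j}\cR\frac{dr}r\le Ck^{C_1}a_j(r_j)^2$. The interval has logarithmic length at most $4\eta$, and $\eta k^{C_1}=k^{-2}$. So the formula for $(a^2)^\cdot$ shows that $a_j\ge a_j(r_j)/2$ on it.

Lemma \ref{l:ode} now yields $I\ge-C$, $J\ge I-C\vartheta$, and
\[
\dot I\ge2\Pi+2J(J-I)-C\vartheta\big(1+|I|+|J|+\sqrt\Pi\big)\,.
\]
Writing $J(J-I)=(J-I)^2+I(J-I)$, we deduce
\begin{equation}\label{e:monotone}
\dot I\ge\Pi+(J-I)^2-C\vartheta I\qquad\text{wherever }I\ge\delta/8\,,
\end{equation}
with $C$ depending on $\delta$ but not on $k$. It is essential that this error is linear in $I$.

Let $M_{j+1}$ be given by Lemma \ref{l:center}(a), with parameter $3\eta$, and set $\eps_{j+1}=\eta^{1-C_2}a_j(r_j)$. By Lemma \ref{l:interior}, $M_{j+1}$ has size $\eps_{j+1}$ if $C_2$ is large. Since $\eps_{j+1}\ge\eta\eps_j$, it is $\eps_{j+1}$-centered. At the radius $r_{j+1}$, both $a^2$ and $w$ jump by at most $C\eta\vartheta a^2$.

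We check \eqref{e:iteration} for $j+1$.
\begin{itemize}
\item The first bound holds because $a_{j+1}(r_{j+1})\ge a_j(r_j)/4$.
\item By \eqref{e:monotone} and the bound on the jumps, $\max\{I,\delta/8\}$ grows by at most a factor $\exp(C\int_0^r\vartheta\frac{ds}s)$ as the radius decreases from $r$. This factor is at most $2$, which gives the second bound.
\item We have $\kappa(M_{j+1})\le(1-3\eta)\kappa(M_j)+\eps_j^{4/3}\le R_{j+1}^{\delta/2}$. If $\eps_{j+1}>R_{j+1}^{\delta/2}$, then Lemma \ref{l:center}(b) with $\Sigma=z+\pi_0$ would contradict the first bound.
\item The monotonicity of $r^{m+2}a^2$, up to the jumps, gives $\eps_{j+1}\le\eps^{1/2}R_{j+1}^{-m}$. Together with $\eps_{j+1}\le R_{j+1}^{\delta/2}$, this gives the last bound.
\end{itemize}
This completes the construction and proves (a) and (b).

\step3 \emph{The limit is positive.} From now on $k$ and $\eta$ are constants, and $o(1)$ refers to $r\to0$. Put $\alpha=\delta/4$. Since $I$ is bounded and $\cR\ge J^2a^2$, Lemma \ref{l:ode} gives
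\[
(w-2\alpha a^2)^\cdot\ge\big((2-o(1))J^2-4\alpha J-o(1)\big)a^2\ge-(2\alpha^2+o(1))a^2\,.
\]
The jumps are $o(a^2)$, and there are boundedly many in each dyadic interval. By (a), $r^{-\alpha}a(r)\to0$. So there are radii $r\to0$ such that $a(s)\le(1+o(1))(s/r)^\alpha a(r)$ for all $s\le r$. Integrating from $0$ to such a radius gives $I(r)\ge\alpha-o(1)$.

By Step 2, $\max\{I,\delta/8\}$ has a finite limit $I_0$, and we have just shown $I_0\ge\delta/4$. Hence $I\to I_0$, and \eqref{e:monotone} holds for all small $r$. This proves (c). Finally $(\log a)^\cdot=J+O(\vartheta)$, which gives (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:suc}]
By the lower density bound, $\spt V\cap\bB_r(z)$ lies within $o(r^N)$ of $\Sigma$ for every $N$. If $z$ were singular, it would therefore be fast. By Proposition \ref{p:fast}, $\eps_j\ge R_j^{I_0+1}$ for large $j$. Then Lemma \ref{l:center}(b) gives $a(r_j)^2\le\eps_j^{9/4}$, which contradicts Proposition \ref{p:fast}(a).
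\end{proof}

\section{Proof of rectifiability}

\subsection{Proof of Proposition \ref{p:flat}}
Let $z$ be singular and let $r$ be a small dyadic radius. Choose $r'\in[20r,40r]$ such that two functions are each at most three times their mean on that interval. These are $\Pi$ and $\cR$ if $z$ is slow, and $\Pi$ and $(J-I)^2$ if $z$ is fast. Define a reference surface $M$ and a number $\fp=\fp(z,r)$ as follows.
\begin{itemize}
\item If $z$ is slow, let $M=z+\pi_{r'}$, $\fp=\Pi(r')+\cR(r')$ and $I_0=0$.
\item If $z$ is fast, let $M$ be the model in use at radius $r'$, and $\fp=\Pi(r')+r^{\delta/4}$.
\end{itemize}
Write $J=J(r')$. By Propositions \ref{p:slow} and \ref{p:fast}, $\sum_r\fp<\infty$ and $J\to I_0$.

Rescale so that $z=0$ and $r=1$. In this section we use the Euclidean structure, with $x=p(X)$ and $y=X-p(X)$. In the fast case this changes $T^\perp Z$ and $\sqrt\be$ by $O(\kappa|y|)$, up to factors $1+o(1)$. Let $\eps^2=\int_{\bB_1}|y|^2\dV$. By \eqref{e:slowvar} and Proposition \ref{p:fast}(b),(d), $\eps$ is comparable to $a(r')$. Hence
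\begin{equation}\label{e:atscale}
\sup_{\spt V\cap\bB_{10}}|y|^2+\int_{\bB_{10}}\be\dV\le C\eps^2\,,\qquad\int_{\bB_{10}}|T^\perp\xi_z|^2\dV\le C\fp\,\eps^2\,,
\end{equation}
where $\xi_z=\rho\nabla\rho(x)+(1+J)y$. Identifying $T_xM$ with the projection onto it, define a quadratic form on $\R^{m+\bar n}$ by
\[
\fq(v)=\int_{\bB_3}|T^\perp v|^2\dV+\inf_{c,\ell}\ \eps^{-2}\int_{\bB_3}\big|T^\perp\big(T_xM\,v+cy+\ell(x)\big)\big|^2\dV\,.
\]
Here $c\in\R$. In the slow case $\ell$ ranges over the affine maps from $M$ to $M^\perp$, and in the fast case $\ell=0$.

\step1 \emph{Nondegeneracy.} We claim that the $(k+1)$-th smallest eigenvalue of $\fq$ is bounded away from $0$ as $r\to0$. Suppose not. Then, along a sequence of radii, there are orthonormal vectors $v_1,\dots,v_{k+1}$ with $\fq(v_j)\to0$.

First, $\eps\to0$. This is clear in the fast case. In the slow case let $\pi$ be the span of the $m$ vectors $v_j$. At some radius in $[1,2]$ we have $\cR=o(\eps^2)$. There \eqref{e:planar} gives $\eps^2\le Ca_\pi^2\le CD_\pi\le C\sum\fq(v_j)$.

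So the $v_j$ are asymptotically tangent to $M$. After a rotation, the fields $T_xM\,v_j$ converge uniformly to the coordinate vectors $e_j$ of $\R^m$. Up to a subsequence, the measures
\[
\eps^{-1}p_\sharp(y\|V\|)\,,\qquad\eps^{-2}p_\sharp(|y|^2\|V\|)\,,\qquad\eps^{-2}p_\sharp(\be\|V\|)
\]
converge on $B_2$ to limits $\bar y$, $h$ and $\bar\tau$. The measure $h$ is nonzero and has bounded density.

Next, $\bar y=0$. In the fast case this holds because $M$ is centered. In the slow case $\bar y$ is defined on all of $\R^m$, since \eqref{e:slowvar} and \eqref{e:standard} apply at every fixed radius. The first variations along $y^i\xi(x)$, with $\xi$ horizontal, and along vertical fields $\zeta(x)$ show that $\bar y$ is harmonic. Taking $\xi$ radial and using $\|T^\perp X\|_{L^2}=o(\eps)$ shows that it is $1$-homogeneous. So $\bar y$ is linear. The optimality of the plane at radius $r'$ gives $\int\psi\,y\otimes x\dV=0$, and hence $\bar y=0$.

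Let $c_j,\ell_j$ attain the infimum in $\fq(v_j)$. By \eqref{e:atscale}, $\|T^\perp(c_jy+\ell_j)\|_{L^2}\le C\eps$. For a vector $v$ normal to $M$ we have $|T^\perp v|^2\ge(1-\be)|v|^2$. Moreover $y$ and $\ell_j$ are asymptotically orthogonal, because $\bar y=0$. It follows that $|c_j|+\eps^{-1}\|\ell_j\|\le C$, and we may assume that $c_j$ converges.

For a compactly supported horizontal field $\xi$, the first variation along $|y|^2\xi$ reads
\begin{equation}\label{e:limit}
\int\big(|y|^2\Div\xi-2\,y\cdot T^\perp\xi\big)\dV=o(\eps^2)\,.
\end{equation}
Take $\xi=\zeta x$ and use \eqref{e:atscale}. Then take $\xi=\zeta e_j$ and use $\fq(v_j)\to0$ and $\bar y=0$. With $\alpha=1+I_0$, we obtain
\[
x\cdot\nabla h=2\alpha h\,,\qquad\partial_jh=2c_jh\quad\text{for }j\le k+1\,.
\]

In the slow case $k+1=m$, so $h$ is a nonzero multiple of an exponential. It cannot be homogeneous of degree $2$, a contradiction.

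In the fast case $k+1=m-1$. Homogeneity forces $c_j=0$, so $h=C_\pm|x_m|^{2\alpha}$ on $\{\pm x_m>0\}$. Thus $T^\perp e_j=o(\eps)$ in $L^2$ for $j<m$, and \eqref{e:atscale} becomes $x_mT^\perp e_m=-\alpha T^\perp y+o(\eps)$. Therefore $x_m^2\bar\tau=\alpha^2h$. On the other hand, the first variation along $\zeta(x)y$ and \eqref{e:limit} with $\xi=\nabla\zeta$ give $\Delta h=2\bar\tau$. Hence $\alpha(2\alpha-1)=\alpha^2$, that is $\alpha=1$. This contradicts $I_0>0$.

The claim is proved. Let $L(z,r)$ be the span of the first $k$ eigenvectors of $\fq$. Then
\begin{equation}\label{e:nondeg}
\dist(v,L(z,r))^2\le C\fq(v)\,.
\end{equation}

\step2 \emph{Comparing two points.} Split each of the two classes into countably many sets $S$ on which $\delta$, and all the constants and thresholds above, can be taken independent of the point. Let $z=0$ and $z'$ belong to $S$, with $|z'|\le r=1$. We denote by primes the objects attached to $z'$. By \eqref{e:nondeg}, it suffices to prove that $\fq(z')\le C(\fp+\fp')$.

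\emph{Slow case.} Since $z'=X-(X-z')$, the first term of $\fq(z')$ is at most $C(\fp+\fp')$. By \eqref{e:atscale}, $z'$ lies within $C\eps$ of $M$. Translating $M$ to $z'$ and using the optimality of $a$, we get $\eps'\le C\eps$. By symmetry $\eps\le C\eps'$. The two planes then differ by $O(\eps)$, because both are $C\eps$-close to $\spt V$, which cannot concentrate near an $(m-1)$-plane. Hence $y'=y+\ell_0(x)+O(\eps^2)$ on the support, for an affine map $\ell_0:M\to M^\perp$. Since $\xi_z=X+Jy$ and $\xi_{z'}=X-z'+J'y'$,
\[
\xi_z-\xi_{z'}=T_xM\,z'+(J-J')y+\ell(x)+O(|J'|\eps^2)
\]
for another such map $\ell$. As $J'^2\eps^2\le C\fp'$, the bound follows from \eqref{e:atscale}.

\emph{Fast case.} The first term of $\fq(z')$ is at most $Cr^\delta$, by the decay to the tangent plane. Let $\bar\eps=\max\{\eps,\eps'\}$. By Lemma \ref{l:center}(c), the two models are $\bar\eps^{5/4}$-close in $C^3$. Together with \eqref{e:atscale}, this shows that $\eps$ and $\eps'$ are comparable. It also shows that replacing $M'$ by $M$ changes $\xi_{z'}$ by $O(\eps^{5/4})$. The radial fields of $M$ centered at $p(0)$ and at $p(z')$ differ by $T_xM\,z'$, up to a tangent vector of length $O(\kappa+\eps)$. Thus
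\[
\big|T^\perp\big(\xi_z-\xi_{z'}-T_xM\,z'-(J-J')y\big)\big|\le C(\kappa+\eps)\sqrt\be+C\eps^{5/4}\,.
\]
Since $\kappa+\eps\le Cr^{\delta/2}$ and $\fp\ge r^{\delta/4}$, we conclude again by \eqref{e:atscale}. \qed

\subsection{Proof of Theorems \ref{t:main} and \ref{t:fast}}
We use two known results, for integers $k\ge1$.
\begin{itemize}
\item (De Lellis--Fleschler \cite{DF}.) A Souslin subset of Euclidean space is countably $k$-rectifiable if all its closed subsets of finite $\cH^k$ measure are.
\item (Azzam--Tolsa \cite{AT}.) Let $\mathfrak m$ be a finite Borel measure with positive and finite upper $k$-density almost everywhere. Set
\[
\beta_2(x,s)^2=\inf_Ls^{-k-2}\int_{\bB_s(x)}\dist(\cdot,L)^2\,d\mathfrak m\,,
\]
where $L$ ranges over the affine $k$-planes. If $\int_0^1\beta_2(x,s)^2\frac{ds}s<\infty$ for $\mathfrak m$-a.e.\ $x$, then $\mathfrak m$ is concentrated on a countably $k$-rectifiable set.
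\end{itemize}
It suffices to show that each set $S$ of Proposition \ref{p:flat} is countably $k$-rectifiable.

Let $k=0$. After a further countable splitting we may assume $C_S\fp(z,r)\le\frac1{10}$ for all $z\in S$ and $r\le r_S$. Then \eqref{e:flat} excludes $r/2<|z-z'|\le r$ for all dyadic $r\le r_S$. So $S$ is discrete, hence countable.

Let $k\ge1$. For each dyadic $r\le r_S$, fix a family of open balls $B$ of diameter $r_B=r$ with bounded overlap, such that every ball of radius $r/4$ lies in one of them. If $B$ meets $S$, choose $z_B\in S\cap B$ with $\fp(z_B,r)\le r+\inf_{S\cap B}\fp(\cdot,r)$, and put $L_B=z_B+L(z_B,r)$. By \eqref{e:flat},
\begin{equation}\label{e:square}
\sum_{B\ni z}r_B^{-2}\dist(z,L_B)^2\le C\qquad\text{for all }z\in S\,.
\end{equation}
The left-hand side is lower semicontinuous, so the bound holds on $\overline S$.

Consider a closed subset of $\overline S$ with finite $\cH^k$ measure. Up to a null set, it is a countable union of compact sets $K$ such that $\mathfrak m=\cH^k\llcorner K$ satisfies $\mathfrak m(\bB_s(x))\le C_Ks^k$ for all $x$ and $s$. The upper density of $\mathfrak m$ is positive almost everywhere. By \eqref{e:square},
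\[
\int\!\!\int_0^{r_S/8}\beta_2(x,s)^2\,\frac{ds}s\,d\mathfrak m(x)\le C\sum_B\frac{\mathfrak m(B)}{r_B^k}\int_B\frac{\dist(z,L_B)^2}{r_B^2}\,d\mathfrak m(z)<\infty\,.
\]
Hence $K$ is countably $k$-rectifiable by \cite{AT}, and so is $\overline S$ by \cite{DF}. \qed

\appendix
\section{Proofs of the auxiliary results}

\begin{proof}[Proof of Lemma \ref{l:sheets}]
Let $f$ be the Lipschitz approximation on $B_{2r}(x)$. By \eqref{e:mutau} and the Sobolev--Poincar\'e inequality for $Q$-valued maps \cite{DS}, there is $P$ with $\int\cG(f,P)^{s_0}\le Cb^{s_0}r^m$. Statements (b) and (c) follow from Chebyshev's inequality, since the approximations agree with $V$ outside sets of small measure. Likewise
\[
\|V\|\big(\bC_{2r}(x)\cap\{\dist(y,P)>s\}\big)\le CEr^m(1+r^2/s^2)\,.
\]
Suppose that a point of $\spt V\cap\bC_{3r/2}(x)$ has $\dist(y,P)\ge2s$, with $s\le r/2$. By the monotonicity formula the left-hand side is then at least $cs^m$. This gives the height bound. The part of $V$ not over $K$ then contributes at most $CE^{1+s_0/(m+2)}r^{m+s_0}\le Cb^{s_0}r^m$ to the integral in (a).

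For (d), let $\mathbf J$ be the tangential Jacobian of $p$. It satisfies $0\le1-\mathbf J\le\be$ and $|1-\mathbf J-\be/2|\le C\be^2$. By the area formula, $p_\sharp(\mathbf J\|V\|)=\mathbf q\,dx$ with $\mathbf q$ integer valued. On the given set $|\mathbf q-Q|\le Ct$, so $\mathbf q=Q$ almost everywhere. The density of $\tau$ is at most $t$ there, so $\be\le t$ at $\|V\|$-almost every point above the set. Hence $\sigma=p_\sharp((1-\mathbf J-\be/2)\|V\|)$ on it, and (d) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:cancel}]
Start from $g_{j_1}=g_+$ and $\mathbf n_{j_1}=g_-\bar\mu$, and let $j$ decrease from $j_1$ to $j_0$. Put $\epsilon=7^{-m}/3$. On each dyadic cube $L$ of side $2^{-j}$ with $\bar\mu(L)>0$, set
\[
U_j=\frac{\mathbf n_j(7L)}{\bar\mu(L)}\,,\qquad g_{j-1}=(g_j-\epsilon U_j)_+\,.
\]
The mass $m_L=\int_L(g_j-g_{j-1})\,d\bar\mu$ is at most $\epsilon\,\mathbf n_j(7L)$. We remove the same mass from $\mathbf n_j$, by setting
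\[
\mathbf n_{j-1}=\mathbf n_j-\sum_{m_L>0}\frac{m_L}{\mathbf n_j(7L)}\,\mathbf n_j\llcorner7L\,.
\]
Then $\frac23\mathbf n_j\le\mathbf n_{j-1}\le\mathbf n_j$. Let $\mathbf n=\mathbf n_{j_0-1}$. Let $F$ be the set where $g_{j_0-1}>0$, with the cubes of zero measure removed. On $F$ we have $\epsilon\sum U_j\le g$.

The step with index $i$ changes $\int\zeta\,d(g_i\bar\mu-\mathbf n_i)$ by at most $\int\operatorname{osc}_i\zeta\,d\mathbf n_i$, where
\[
\operatorname{osc}_i\zeta(x)=\sup\{|\zeta(x')-\zeta(x)|:|x'-x|_\infty\le4\cdot2^{-i}\}\,.
\]
Since $\mathbf n_i\le(3/2)^{i-j}\mathbf n_j$ for $i>j$,
\[
\Big|\int\zeta g\,d\bar\mu-\int\zeta\,d(g_j\bar\mu-\mathbf n_j)\Big|\le\sum_{i>j}(3/2)^{i-j}\int\operatorname{osc}_i\zeta\,d\mathbf n_j\,.
\]
For $j=j_0-1$ this gives (b), because $\operatorname{osc}_i\zeta$ carries a factor $2^{-i}$. In the situation of (a), let $L\ni x$ be the cube of side $2^{-j}$. Then $\zeta$ and all $\operatorname{osc}_i\zeta$ with $i>j$ vanish outside $7L$. So $\int\zeta g\,d\bar\mu\ge-C2^{-j}\Lip(\zeta)\,\mathbf n_j(7L)$, which proves (a).
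\end{proof}

\begin{proof}[Proof of Lemma \ref{l:interior}]
We follow \cite[Section 4]{BDF}. Let $v=X-p(X)$. The Euclidean Hessian of $\frac12|v|^2$ is $T_xM^\perp-\mathrm{II}_M\cdot v+O(|v|^2)$. The Euclidean mean curvatures of $M$ and $V$ are normal to $\cN$, while $v$ is a chord of $\cN$. So their scalar products with $v$ are $O(|v|^2)$. It follows that, weakly on $V$,
\[
\Delta_V|v|^2\ge c\,|T_XV-T_xM|^2-C|v|^2\,.
\]
Testing with the square of a cutoff gives the tilt bound. The mean value inequality for subsolutions on varifolds with bounded mean curvature \cite{Allard,Simon}, on balls of radius $\eta/2$, gives the height bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:curved}]
Set $t=\eps^{1/(4m)}$. Above a ball $B_s(x)\subset M$, compare $\bT_1$ with the Euclidean cylinder over $T_xM$. The two projections differ by $O(s(\kappa s+\eps))$. The two metrics, and the two horizontal planes, differ by $O(\kappa s+\eps)$.

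For $s\ge c\eta$ the Euclidean tilt excess is therefore small. The mass ratio is bounded, by the monotonicity formula and $\eps\le s$. By Allard's compactness and constancy theorems, the mass ratio is close to an integer. By continuity in $(x,s)$, this integer is $Q$. By \eqref{e:mutau}, the same is true at smaller radii as long as the tilt excess stays small. Consequently the Euclidean triple $(x,s,Ct)$ is admissible whenever $s\le Ct^4$ and $\tau(B_{s'}(x))\le Ct\,s'^m$ for all $s'\ge s$.

Let $\Omega$ be the set where the maximal function of $\tau$ exceeds $t$. Then $t|\Omega|\le C\eps^2$, and the Whitney cubes $L$ of $\Omega$ which are near $B_{1-\eta}$ have side at most $t^4$. Let $\varphi_L$ be a partition of unity, and assume $\|\zeta\|_{C^1}\le1$. In the integrals of $\zeta\varphi_L$, passing to the Euclidean cylinder costs $O(t^4|L|)$. Admissibility and Theorem \ref{t:signed} give
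\[
\Big|\int\zeta\varphi_L\,d\nu\Big|\le Ct|L|\,,\qquad\int\zeta\varphi_L\,d\sigma\le Ct\,\varpi(Ct)|L|\quad\text{if }\zeta\ge0\,.
\]
Off $\Omega$ the comparison applies at all small radii, so $\tau+|\nu|$ has density at most $Ct$. The proof of Lemma \ref{l:sheets}(d) then gives $|\sigma|\le Ct\,\tau$. Summing these contributions and decreasing $\beta$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:ode}]
Write $\|V\|=\cF(x,y,T)\|V\|_0$, where $\cF$ is the ratio of the two area elements. The function $\cF-1$ is $O(\kappa)$ in $C^3$ and vanishes at $y=0$. Since $M$ is minimal, $\partial_y\cF$ also vanishes when $y=0$ and $T$ is horizontal. Hence
\[
|\cF-1|+|\partial_x\cF|\le C\kappa(|y|^2+|y|\sqrt\be)\,,\qquad|\partial_y\cF|\le C\kappa(|y|+\sqrt\be)\,,\qquad|\partial_T\cF|\le C\kappa|y|\,.
\]
For a field $\xi$ with horizontal and vertical parts $\xi^h$ and $\xi^v$, stationarity reads
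\begin{equation}\label{e:perturbed}
\int\Div_T\xi\dV=-\int\big(\partial_x\cF\cdot\xi^h+\partial_y\cF\cdot\xi^v+\partial_T\cF[T^\perp\nabla\xi\,T]\big)\,d\|V\|_0\,.
\end{equation}
We have $\nabla Z=\mathrm{Id}+\mathcal S(x)$, where $\mathcal S$ is horizontal and $\|\mathcal S\|_{C^1}\le C\kappa$.

Take first $\xi=\psi|y|^2Z$. The right-hand side of \eqref{e:perturbed} is $O(\eps^3)$. The term with $\mathcal S$ is $O(\kappa a^2)$, and $\int|y|^2|T^\perp Z|^2\dV\le C\eps^4$. This gives the formula for $(a^2)^\cdot$.

Next take $\xi=\phi y$. By Euler's identity for the quadratic part of $\cF-1$, the derivative of $\cF$ along vertical dilations is $2(\cF-1)+O(|y|^3+|y|\be)$. The term with $\nabla\phi$ on the right of \eqref{e:perturbed} is $O(\kappa a^2)$. Setting $\Phi=2r^{-m}\int\phi\,(\cF-1)\,d\|V\|_0$, we get
\[
D+\Phi=a^2+G+O(\kappa a^2+\eps^3)\,.
\]
Taylor expansion of $\phi$ in $|y|^2$ gives
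\[
w=2r^{-m}\int\phi(\rho/r)\,d\nu+\Phi-a^2+O(\eps^3)\,.
\]
Lemma \ref{l:curved} now yields $|w|\le C\eps^2$ and, since $\Phi$ cancels, $w\le G+C(\kappa a^2+\mathsf E)$. As $|\Phi|\le C\kappa(a^2+a\sqrt D)+C\eps^3$, we also get
\begin{equation}\label{e:Dbound}
D+\Big|\int\phi(\rho/r)\,d\nu\Big|\le C\big(a^2+a\sqrt\cR+|w|+\mathsf E\big)\,.
\end{equation}

Finally take $\xi=\phi Z$, and subtract $Q$ times the same identity for $M$. Here $|T^\perp\nabla\xi\,T|\le C(\phi\sqrt\be+\psi|T^\perp Z|)$. We obtain
\[
\dot w=2\cR+2r^{-m}\int\phi(\rho/r)\tr\mathcal S\,d\nu+O\big(\kappa(a^2+D+a\sqrt\cR)+\eps^3\big)\,.
\]
Apply Lemma \ref{l:curved} to the nonnegative function $\phi(\rho/r)(C\kappa-\tr\mathcal S)$. It shows that the integral is at least $-C\kappa(D+|\int\phi(\rho/r)\,d\nu|)-C\mathsf E$. With \eqref{e:Dbound}, this gives the inequality for $\dot w$.

Let $r\ge\frac34$. By Lemma \ref{l:interior}, the restriction of $M$ to radius $\frac12$ has size $Ca(r)$. Hence $|w(\frac14)|\le Ca(r)^2$. Integrating the inequality for $\dot w$ from $\frac14$ to $r$, where $a\le Ca(r)$, gives the last claim.
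\end{proof}

\begin{proof}[Proof of Lemma \ref{l:center}]
By interior regularity, all derivatives of a model are bounded by powers of $\eta^{-1}$ at distance $c\eta$ from its boundary. We shrink the domain by a small multiple of $\eta$ finitely many times.

(a) This is a variant of the construction in \cite[Section 6]{BDF}. Let $\cL$ be the Jacobi operator of $M$. It is formally self-adjoint and equals $\Delta_M$ up to lower order terms of size $O(\kappa)$. Let $\mathsf p$ be the off-diagonal block of $T$. Applying \eqref{e:perturbed} to $y^i\xi(x)$, with $\xi$ horizontal, gives the integration by parts formula
\[
\int(y^i\Div\xi+\mathsf p^i\cdot\xi)\dV=O(\eps^2\|\xi\|_{C^1})\,.
\]
Apply \eqref{e:perturbed} also to a vertical field $\zeta(x)$, linearize in $(y,\mathsf p)$ and integrate by parts. For $\mathcal Y=Q^{-1}p_\sharp(y\|V\|)$ this gives
\[
\int\cL\zeta\cdot d\mathcal Y=O(\eps^2\|\zeta\|_{C^2})\,.
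\]

Let $\zeta_0\in C^\infty_c(B_1)$ equal $1$ on $B_{1-\eta/4}$. For $\zeta\in C^1_c(B_{1-\eta/2};\R^n)$, let $\cL^{-1}\zeta$ solve the Dirichlet problem in $B_1$, so that $\|\cL^{-1}\zeta\|_{C^2}\le C\|\zeta\|_{C^1}$. Define a distribution $v$ by
\[
\langle v,\zeta\rangle=\int\big(\zeta-\cL(\zeta_0\cL^{-1}\zeta)\big)\cdot d\mathcal Y\,.
\]
Then $\cL v=0$, and $|\langle v-\mathcal Y,\zeta\rangle|\le\eta^{-C}\eps^2\|\zeta\|_{C^1}$. Interior estimates bound any fixed $C^i$ norm of $v$ by $\eta^{-C}(\av(M)+\eps^2)\le\eta^{-C}\eps$. The inverse function theorem provides a minimal graph $v'$ with $\|v'-v\|_{C^{20}}\le\eta^{-C}\eps^2$ in the interior. Let $M'$ be the geodesic ball of radius $1-\eta$ in this graph.

Up to a change of frame, the new height is $y-v'(x)+O(\eta^{-C}\eps^2)$, and the new projection differs from the old one by $O(\eta^{-C}\eps)$. By Lemma \ref{l:curved}, $\av(M')\le\eta^{-C}\eps^2$.

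Now let $M$ be centered, so that $\alpha=\|v'\|_{C^{20}}\le\eta^{-C}\eps^{3/2}$. The claims on centering and on $\kappa$ follow, and $a^2$ changes by $O(\alpha\eps)$. The weights $\phi$ and $\phi_1$ of $M$ and $M'$ differ by $O(\alpha)$ in $C^1$. By Lemma \ref{l:curved},
\[
\int(\phi-\phi_1)\dV-Q\int_M(\phi-\phi_1)=O(\alpha\eps)\,.
\]
Moreover $\int_M\phi_1-\int_{M'}\phi_1=O(\alpha^2)$, because $M'$ is minimal and the normal derivative of $\phi_1$ vanishes on $M'$. So $w$ also changes by $O(\alpha\eps)$.

(b) Write $\Sigma$ as the graph of a Euclidean normal field $f$ over $M$. On $\spt V$ we have $X-p(X)=f(x)+O(\eps^2)$, so $|f(x)|\le C\eps$ there. Lemma \ref{l:curved}, applied to $|f|^2$ times a cutoff, gives $\|f\|_{L^2}\le\eta^{-C}\eps$. Interpolating with the bounds on high derivatives, we get $\|f\|_{C^4}\le\eps^{9/10}$. Hence
\[
a^2\le C\eps^3+C\av(M)\|f\|_{C^1}\le\eps^{9/4}\,.
\]

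(c) Write $M'$ as the graph of $f$ over $M$. As in (b), $\|f\|_{C^4}\le\eps^{9/10}$. The two heights thus differ by $f(x)+O(\eps^{9/5})$. Subtracting the two averages and using Lemma \ref{l:curved}, we find $|\int_M\zeta\cdot f|\le C\eps^{3/2}\|\zeta\|_{C^1}$. Interpolating once more gives $\|f\|_{C^3}\le\eps^{5/4}$.
\end{proof}

\end{document}
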